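\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rmk}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\rr}{\mathsf{r}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
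\allowdisplaybreaks

\begin{document}

\title{\textsc{\Large\textbf{Global existence and finite time blow-up for planar non-homogeneous inviscid fluids with Ekman pumping}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
We study the two-dimensional density-dependent incompressible Euler equations with the damping term $\alpha\rho^\gamma u$, where $\gamma\in\{0,1\}$. For $\gamma=1$ and $\alpha>0$, Bravin and Fanelli proved that any initial velocity generates a global solution, provided the density is close enough to a constant. We first prove the same for $\gamma=0$, a case which they left open.

We then show that the hypothesis on the density can be neither removed nor made independent of the velocity. For every $\alpha\geq0$ and \emph{every} smooth non-constant initial density, we construct a smooth initial velocity of finite energy whose solution blows up in finite time. There is no external force and no boundary, and the velocity can be taken arbitrarily small in $L^2\cap C^\beta$, for any $\beta<1$. The undamped equations are included.
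}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35B44, 35A01, 76B03 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize incompressible Euler equations; variable density; damping; global existence; finite time blow-up.}

\section{Introduction}

Friction at the bottom of a rapidly rotating fluid drains kinetic energy from the whole water column. In planar models of the ocean this mechanism, the Ekman pumping, appears as a linear damping of the velocity. Variations of the density work in the opposite direction, because they create vorticity. This paper is about which of the two effects prevails.

\subsection{The equations under study}

We consider, in $\R_+\times\R^2$, the system
\begin{equation}\label{eq:E}
\left\{\begin{array}{l}
\partial_t\rho+u\cdot\nabla\rho=0\\[.5ex]
\rho\,(\partial_tu+u\cdot\nabla u)+\nabla\Pi+\alpha\,\rho^\gamma\,u=0\\[.5ex]
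\dv u=0\,,
\end{array}\right.
\end{equation}
with $\alpha\geq0$ and $\gamma\in\{0,1\}$. All initial data $(\rho_0,u_0)$ are assumed to satisfy
\begin{equation}\label{eq:data}
\dv u_0=0\,,\qquad 0<\inf\rho_0\leq\sup\rho_0<+\infty\,.
\end{equation}

\subsection{Previous results}

For $\alpha=0$, local well-posedness was proved in \cite{D,DF} in the Besov spaces $B^s_{p,r}$ with $p>1$ and
\begin{equation}\label{eq:Lip}
s>1+\frac2p\,,\qquad\mbox{or}\qquad s=1+\frac2p\ \mbox{ and }\ r=1\,.
\end{equation}
Paper \cite{DF} also shows that the lifespan tends to infinity as $\rho_0$ tends to a constant. Global solutions near the Couette flow were obtained in \cite{CWZZ}.

The case $\alpha>0$ was studied by Bravin and Fanelli \cite{BF}. In any dimension and for both values of $\gamma$, they proved global existence when $u_0/\alpha$ is small in $L^2\cap B^1_{\infty,1}$. In the plane, and only for $\gamma=1$, they allowed any $u_0$, provided $\rho_0-1$ is small in terms of $u_0/\alpha$. They left open the corresponding statement for $\gamma=0$. Whether some smallness is really needed in the plane remained open as well.

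To our knowledge, the only singularities known for the planar density-dependent equations are those of C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM}. They require source terms, of H\"older class $C^{1,\sigma}$ with $\sigma<\sqrt{4/3}-1$, in both the mass and the momentum equations.

Much more is known for related systems. Cascades of layers on smaller and smaller scales were introduced as a blow-up mechanism by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ,CM}. Alp\"oge and Buckmaster \cite{AB} used them for the Boussinesq system with a smooth force. Blow-up from smooth data without force was obtained for the three-dimensional Euler equations by OpenAI \cite{OAI}; see also \cite{Z,ABC}. For the unforced Boussinesq system without boundary, it is due to Elgindi and Pasqualotto \cite{EP} for $C^{1,\sigma}$ data, and to Chen, Hou and Xiang \cite{CHX} for smooth data on $\T^2$. Shao, Wei and Zhang \cite{SWZ} treated the axisymmetric Euler equations with swirl. They also report there a companion result for the Boussinesq system on $\R^2$, in which the initial velocity is prescribed and the temperature is constructed.

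\subsection{Main results and strategy of the proof: an overview}

\paragraph*{The results.}
Theorem \ref{th:global} gives global existence for large planar velocities, for both values of $\gamma$. Our main result, Theorem \ref{th:blow}, shows that smooth solutions of \eqref{eq:E} do blow up, and that \emph{any} non-constant density is enough for this.

\paragraph*{Approach.}
For Theorem \ref{th:global}, we put the variable part of the damping in the source term. This costs a small fraction of the decay rate, and the estimate of Vishik \cite{V} can then be used as in \cite{DF,BF}.

For Theorem \ref{th:blow}, we follow one particle. Its acceleration plays the role of gravity. We add to the initial velocity a sequence of oscillating layers, localised around that particle. Each layer creates a steep unstable stratification, which is almost horizontal and almost free of shear at a certain time. The Rayleigh--Taylor instability then amplifies the next layer by an exponentially large factor.

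Several ideas are borrowed.
\begin{itemize}
\item From \cite{OAI} we take the correction of a layer by a two-point boundary value problem in time, whose coercivity needs only an \emph{upper} bound on the pressure Hessian. We also take the asymmetric profiles which preserve that bound, and the use of the phase as an independent variable. The role of such a bound for the action functional goes back to Brenier \cite{B}.
\item The idea of starting each new layer when the vorticity of the previous one returns to zero is due to Chen, Hou and Xiang \cite{CHX}; see the account in \cite{SWZ}.
\item Endpoint corrections of the Lagrangian map, with phase variables and time weights, are used in \cite{SWZ}.
\end{itemize}

Our setting differs from these works in two ways. First, there is no external gravity, and the density enters the inertia and the damping. Second, the density is prescribed, so only the velocity may be modified; this is the purpose of the two preparatory layers of Subsection \ref{ss:first}. On the technical side, we use neither Gevrey classes nor high order expansions. Each layer is corrected by a single contraction argument, and the smallness of its initial trace is proved afterwards.

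\subsection*{Organisation of the paper}
The results are stated in Section \ref{s:results}, and Section \ref{s:tools} collects the tools. Theorem \ref{th:global} is proved in Section \ref{s:global}. In Section \ref{s:layer} we add one layer to a given solution. In Section \ref{s:cascade} we iterate this operation and prove Theorem \ref{th:blow}. A linear estimate is postponed to the Appendix.

\subsection*{Notation}
We set $v^\perp=(-v_2,v_1)$, $v\wedge w=v^\perp\cdot w$ and $H^\infty=\bigcap_kH^k(\R^2)$. The adjugate of a matrix $F$ is $F^\sharp$, and its rows are $F_1,F_2$. If $\det F=1$, then $F^T(Fe)^\perp=e^\perp$ for all $e$. The inequality $H\leq K$ means that $Hv\cdot v\leq K|v|^2$ for all $v$. A dot denotes a time derivative.

\section{Main results}\label{s:results}

\subsection{Global existence for large velocities}

Let $E:=L^2\cap B^1_{\infty,1}$.

\begin{thm}\label{th:global}
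There is an absolute constant $C_0$ with the following property. Let $\alpha>0$ and $\gamma\in\{0,1\}$, and let $(s,p,r)$ satisfy \eqref{eq:Lip} with $p\geq2$. Let $\nabla\rho_0\in B^{s-1}_{p,r}$ and $u_0\in L^2\cap B^s_{p,r}$. Set $\mc U:=\|u_0\|_E/\alpha$ and assume that
\begin{equation}\label{eq:small}
\zeta\,:=\,\|\rho_0-1\|_{B^1_{\infty,1}}\,\exp\big(C_0\,e^{C_0\,\mc U}\big)\,\leq\,\frac12\,.
\end{equation}
Then the solution of \eqref{eq:E} is global, and
\[
\|u(t)\|_E\,\leq\,C_0\,e^{C_0\,\mc U}\,\|u_0\|_E\;e^{-(1-\zeta)\alpha t}\qquad\mbox{for all }t\geq0\,.
\]
\end{thm}

For large $\mc U$, condition \eqref{eq:small} has the same double exponential form as the condition of \cite[Theorem 2.6]{BF}, which covers $\gamma=1$.

\subsection{Blow-up for every non-constant density}

\begin{thm}\label{th:blow}
Let $\alpha\geq0$ and $\gamma\in\{0,1\}$. Let $\rho_0$ be any non-constant function satisfying \eqref{eq:data}, with $\nabla\rho_0\in H^\infty$. Let $0<\beta<1$ and $\delta_0>0$. Then there is a divergence-free $u_0\in H^\infty$, with
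\[
\|u_0\|_{L^2}+\|u_0\|_{C^\beta}\leq\delta_0\,,
\]
such that the lifespan $T^*$ of the solution of \eqref{eq:E} satisfies $T^*\leq\delta_0$. Moreover,
\[
\limsup_{t\to T^*}\|\nabla\rho(t)\|_{L^\infty}=+\infty\qquad\mbox{and}\qquad\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=+\infty\,.
\]
\end{thm}

Homogeneous planar flows are globally regular, with or without damping. Hence we obtain a characterisation.

\begin{cor}
Let $\alpha\geq0$, $\gamma\in\{0,1\}$ and $\nabla\rho_0\in H^\infty$. The solution of \eqref{eq:E} is global for all divergence-free $u_0\in H^\infty$ if and only if $\rho_0$ is constant.
\end{cor}

\subsection{A few comments on the main results}

\paragraph*{Necessity of the smallness conditions.}
The data of Theorem \ref{th:blow} belong to all the spaces used in \cite{BF}. So the threshold on $\rho_0-1$ in Theorem \ref{th:global} must depend on the velocity, in whatever norm $\rho_0-1$ is measured. Also, in the small velocity results of \cite{BF}, the space $B^1_{\infty,1}$ cannot be replaced by $C^\beta$ with $\beta<1$.

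\paragraph*{What is not proved.}
We do not know whether the double exponential in \eqref{eq:small} is optimal. We make no claim on the stability of the singularity.

\section{Toolbox}\label{s:tools}

\subsection{Local theory and Besov estimates}

The next statement is contained in Proposition 4.1 and Lemma 4.2 of \cite{BF}, which build on \cite{D,DF}.

\begin{prop}\label{p:local}
Let $\alpha\geq0$, $\gamma\in\{0,1\}$, $p\geq2$, and assume \eqref{eq:Lip}. If $\nabla\rho_0\in B^{s-1}_{p,r}$ and $u_0\in L^2\cap B^s_{p,r}$, then \eqref{eq:E} has a unique maximal solution on some interval $[0,T^*[$, with $\nabla\rho$ weakly continuous in $B^{s-1}_{p,r}$ and $u,\nabla\Pi$ weakly continuous in $L^2\cap B^s_{p,r}$. If $T^*<+\infty$, then $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=+\infty$. When $p=+\infty$, this last assertion requires $\nabla u_0\in L^{p_0}$ for some $2<p_0<+\infty$.
\end{prop}

If $p=+\infty$ and $s>1$, the extra requirement holds for large $p_0$, by interpolation between $L^2$ and $B^s_{\infty,r}$. If $(s,p,r)=(1,\infty,1)$, we use instead that the local existence time is bounded below in terms of the bounds in \eqref{eq:data} and of $\|\rho_0\|_{B^1_{\infty,1}}+\|u_0\|_E$, as in \cite{DF}.

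We need the following facts from \cite[Chapters 2 and 3]{BCD} and \cite{DF}. The space $B^1_{\infty,1}$ is an algebra, and
\begin{equation}\label{eq:besov}
\|v\|_E\approx\|v\|_{L^2}+\|\curl v\|_{B^0_{\infty,1}}+\|\dv v\|_{B^0_{\infty,1}}\,,\qquad
\|\dv(u\cdot\nabla u)\|_{B^0_{\infty,1}}\leq C\|u\|_{B^1_{\infty,1}}^2
\end{equation}
when $\dv u=0$. If moreover $\partial_tf+u\cdot\nabla f=h$ and $W(t):=1+\int_0^t\|u\|_E$, then
\begin{align}
\|f(t)\|_{B^1_{\infty,1}}&\leq e^{CW(t)}\,\|f(0)\|_{B^1_{\infty,1}}\qquad\mbox{if }h=0\,,\label{eq:tr1}\\
\|f(t)\|_{B^0_{\infty,1}}&\leq C\,W(t)\Big(\|f(0)\|_{B^0_{\infty,1}}+\int_0^t\|h\|_{B^0_{\infty,1}}\Big)\,.\label{eq:tr0}
\end{align}
Estimate \eqref{eq:tr0} is due to Vishik \cite{V}; see \cite[Theorem 3.18]{BCD}.

\subsection{Lagrangian formulation}\label{ss:lag}

In the rest of this section, and in Sections \ref{s:layer} and \ref{s:cascade}, the letters $s,p,r$ are not Besov indices. We call $\vr$ the initial density, and assume that $\nabla\vr\in H^\infty$ and $\vr(0)=1$. We set $\vr_*:=\inf\vr>0$.

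Let $X(t,a)$ be the flow of $u$. If $\alpha>0$, we use $(1-e^{-\alpha t})/\alpha$ as the time variable, and still call it $t$. The momentum equation then says that
\[
\D X\,,\qquad\mbox{where}\qquad\D:=\vr\,\partial_t^2+\mu\,\partial_t\,,\qquad\mu(t,a):=\alpha\,\frac{\vr^\gamma-\vr}{1-\alpha t}\,,
\]
is a gradient in Eulerian variables. Note that $\mu(t,0)=0$. Set $F:=DX$ and $B:=D(\D X)$. System \eqref{eq:E} becomes
\begin{equation}\label{eq:L}
B_1\wedge F_1+B_2\wedge F_2=0\,,\qquad\det F=1\,,\qquad X(0)=\id\,.
\end{equation}
The first equation says that $H:=-BF^{-1}$ is symmetric. Up to a positive function of time, $H$ is the Hessian of the pressure.

Let $\mc S_T$ be the set of solutions of \eqref{eq:L} such that, for all $k$, the map $X-\id$ belongs to $C^4([0,T];H^k)$. We call $\|X\|_k$ its norm in that space. If $X\in\mc S_T$, then $X(t)$ is a proper local diffeomorphism of $\R^2$, hence a diffeomorphism. So $X$ defines a smooth solution of \eqref{eq:E}.

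We fix $K\geq1$ and $T_0\leq1$ such that
\begin{equation}\label{eq:T0}
\alpha\,T_0\leq\frac12\qquad\mbox{and}\qquad K\,T_0^2+T_0\sup_{[0,T_0]\times\R^2}|\mu|\leq\frac{\vr_*}4\,.
\end{equation}

\subsection{Plane layers}

Here all quantities are evaluated at the label $a=0$. By the definition of $H$,
\begin{equation}\label{eq:Gamma}
\ddot F+HF=\Gamma\,,\qquad\mbox{where}\qquad\Gamma:=-\ddot X\otimes\nabla\vr-\dot X\otimes\nabla\mu\,.
\end{equation}
Given a unit vector $e$, we define functions $r>0$, $\nu=(\cos\theta,\sin\theta)$, $p$, $g$ and $V$ of time by
\[
Fe=r\,\nu\,,\qquad\Gamma e=p\,\nu-g\,\nu^\perp\,,\qquad V:=\frac{\ddot r-p}{r}=\dot\theta^2-\nu\cdot H\nu\,.
\]
The last equality is the component of \eqref{eq:Gamma} along $\nu$. One may think of $\Gamma e$ as gravity, and of $p$ as the slope of the material line with direction $e$.

An \emph{amplitude} is a solution $y$ of
\[
\ddot y=Vy\,,\qquad y(0)=0\,.
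\]
We associate with it the functions
\[
z:=y\,\nu\,,\qquad\Omega:=r\dot y-\dot ry\,,\qquad\Lambda:=g\,y-2\,\Omega\,\dot\theta\,.
\]
Writing $z=(y/r)Fe$ and using \eqref{eq:Gamma}, one finds
\begin{equation}\label{eq:ident}
\frac{d}{dt}\frac yr=\frac{\Omega}{r^2}\,,\qquad\dot\Omega=-p\,y\,,\qquad\ddot z+Hz=-\frac\Lambda r\,\nu^\perp\,.
\end{equation}
For any real $c$, the inverse of $F-c\,z\otimes e^\perp$ is $\big(I+c\,(y/r)\,e\otimes e^\perp\big)F^{-1}$. Therefore
\begin{equation}\label{eq:hess}
\big(HF+c\,\ddot z\otimes e^\perp\big)\big(F-c\,z\otimes e^\perp\big)^{-1}=H-c\,\Lambda\;\nu^\perp\otimes\nu^\perp\,.
\end{equation}
So a layer with $\Lambda\geq0$ lowers the Hessian where $c\geq0$.

\begin{lemma}\label{l:mono}
If $H\leq K$, $T\leq T_0$ and $\dot y(0)>0$, then $y>0$ and $\dot y>0$ on $]0,T]$.
\end{lemma}

\begin{proof}
We have $V\geq-K$. Hence $y\dot y(t)=\int_0^t(\dot y^2+Vy^2)\geq(1-KT^2)\int_0^t\dot y^2>0$.
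\end{proof}

\section{Global existence: proof of Theorem \ref{th:global}}\label{s:global}

We write the momentum equation as
\[
\partial_tu+u\cdot\nabla u+\alpha u+\nabla\Pi=f\,,\qquad f:=\Big(1-\frac1\rho\Big)\big(\nabla\Pi+(1-\gamma)\,\alpha\,u\big)\,.
\]
Set $U:=\|u\|_E$, $W:=1+\int_0^tU$ and $R:=\|1/\rho-1\|_{B^1_{\infty,1}}$. By \eqref{eq:besov},
\[
\|\nabla\Pi\|_E\leq C\,(U^2+\|f\|_E)\qquad\mbox{and}\qquad\|f\|_E\leq C\,R\,(\|\nabla\Pi\|_E+\alpha U)\,.
\]
So there is an absolute $c>0$ such that $\|f\|_E\leq CR\,(U+\alpha)\,U$ as long as $R\leq c$. We apply the energy estimate to $e^{\alpha t}u$ and estimate \eqref{eq:tr0} to $e^{\alpha t}\curl u$. For an absolute constant $C_1\geq1/c$, this gives
\begin{equation}\label{eq:U}
e^{\alpha t}\,U\leq C_1\,W\,Z\,,\qquad Z(t):=U(0)+\int_0^te^{\alpha t'}R\,(U+\alpha)\,U\,dt'\,.
\end{equation}

Let $\overline W:=e^{4C_1\mc U}$, and consider the largest time interval on which $W\leq2\overline W$. There, \eqref{eq:tr1} gives $R\leq\overline R:=Ce^{2C\overline W}\|\rho_0-1\|_{B^1_{\infty,1}}$. If $C_0$ is large enough, then $8C_1\overline W^2\overline R\leq\zeta$. In particular $R\leq c$, so \eqref{eq:U} holds and
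\[
\dot Z\leq2C_1\overline W\,\overline R\,(U+\alpha)\,Z\,,\qquad\mbox{whence}\qquad Z(t)\leq2\,U(0)\,e^{\zeta\alpha t}\,.
\]
Inserting this into \eqref{eq:U}, we get
\[
\dot W=U\leq2C_1\,U(0)\,W\,e^{-(1-\zeta)\alpha t}\,.
\]
Since $\zeta\leq1/2$, it follows that $W\leq\overline W$. By continuity, these bounds hold on the whole of $[0,T^*[$. They give the stated decay, and they bound $\int\|\nabla u\|_{L^\infty}dt$, $U$ and $R$. Proposition \ref{p:local} and the comments after it show that $T^*=+\infty$.\qed

\section{Adding a layer to a solution}\label{s:layer}

We work in the setting of Subsection \ref{ss:lag}. Objects attached to the new solution carry a subscript $+$.

\begin{prop}\label{p:layer}
There is an absolute constant $A_0$ such that the following holds for all $A\geq A_0$ and all $M$ large enough, depending on $\vr,\alpha,K,A$. Set $\ell:=M^{-A}$ and let $0<\eps\leq\ell$. Let $X\in\mc S_T$ with $1/M\leq T\leq T_0$, let $e$ be a unit vector and $y$ an amplitude. Assume that
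\[
\|X\|_6\leq M\,,\qquad\|z\|_{C^4}\leq M\,,\qquad H\leq K_0\ \mbox{ on }[0,T]\times\R^2\,,\qquad\Lambda\geq-K_1\ \mbox{ on }[0,T]\,,
\]
where $K_1\geq0$ and $K_0+K_1+1/M\leq K$. Then there is $X_+\in\mc S_T$ with the following properties.
\begin{enumerate}[(i)]
\item $H_+\leq K_0+K_1+1/M$ on $[0,T]\times\R^2$.
\item At the label $a=0$, the functions $F_+$ and $\Gamma_+$ depend continuously on $y$, and
\[
\|F_+-F+z\otimes e^\perp\|_{C^4}+\|\Gamma_+-\Gamma\|_{C^2}\leq1/M\,.
\]
\item $\|X_+\|_6\leq\eps^{-A_0}$ and $\|X_+\|_k\leq(\|X\|_k+1/\eps)^{C_k}$ for $k\geq6$, with $C_k=C_k(\vr,\alpha)$. Also $\|(\dot X_+-\dot X)(0)\|_{L^2\cap C^\beta}\leq M^{A_0}\ell^{1-\beta}$ for $0<\beta<1$.
\item Let $k\geq1$, and let $I=[t',t'']\subset[0,T-1/M]$ be an interval on which $V\geq\kappa^2$. Assume that $\|X\|_{4k+5}\leq M$ and $\kappa|I|\geq(4k+4)\log(1/\eps)$. Then
\[
\|X_+-X\|_{C^2([0,t'];H^k)}\leq\eps\,M^{C}\,,\qquad\mbox{with }C=C(k,A,\vr,\alpha)\,.
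\]
\end{enumerate}
\end{prop}

The proof takes the rest of this section. In Subsections \ref{ss:two}--\ref{ss:corr}, the exponents $C$ are absolute, and multiplicative constants are absorbed by taking $M$ large. We choose $A_0$ larger than the finitely many exponents which occur there, so that each term $M^C\ell$ is at most $M^{-2}$.

\subsection{Two-scale formulation}\label{ss:two}

Let $\T=\R/2\pi\mathbb Z$. We look for
\begin{equation}\label{eq:ansatz}
X_+(t,a)=X(t,a)+\ell\eps\;\xi\Big(t,\frac a\ell,\frac{e^\perp\cdot a}{\ell\eps}\Big)\,,\qquad\xi=\xi(t,b,\vt)\,,\quad(b,\vt)\in\R^2\times\T\,.
\end{equation}
The coefficients $F,B,H,\vr,\mu$ are now evaluated at $a=\ell b$. Set $\nabla_\eps:=\eps\nabla_b+e^\perp\partial_\vt$, and define $D_\eps$, $\dv_\eps$ and $\curl_\eps$ accordingly. Then $F_+=F+D_\eps\xi$ and $B_+=B+D_\eps\D\xi$.

The symbol of $\nabla_\eps$ vanishes only on a null set. So $L^2(\R^2\times\T)^2$ is the orthogonal sum of the $\dv_\eps$-free fields and the $\curl_\eps$-free fields. We call $\PP$ and $\QQ$ the two projectors; they commute with translations. The rows of $F$ and $B$ are $\curl_\eps$-free. Hence $X_+$ solves \eqref{eq:L} if $\xi(0)=0$ and $\mc E(\xi)=0$, where
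\[
\mc E(\xi):=\Big(\PP\big[F^T\D\xi-B^T\xi+(D_\eps\xi)^T\D\xi\big]\,,\ \QQ\big[F^\sharp\xi+\tfrac12(D_\eps\xi)^\sharp\xi\big]\Big)\,.
\]

Let $\mc H$ be the space with norm $\|f\|_{H^2}+\|\nabla_\eps f\|_{H^2}$. Recall that $H^2(\R^2\times\T)$ is an algebra, embedded in $L^\infty$. If $\curl_\eps v=0$, then $\curl_\eps(fv)=\nabla_\eps f\wedge v$ and $\dv_\eps(fv^\perp)=\nabla_\eps f\cdot v^\perp$. Therefore
\begin{equation}\label{eq:bil}
\|\PP(fv)\|_{\mc H}+\|\QQ(fv^\perp)\|_{\mc H}\leq C\,\|f\|_{\mc H}\,\min\big\{\|v\|_{H^2},\|v\|_{W^{2,\infty}}\big\}\,.
\end{equation}
Every term of $\mc E$ has this form. We use the spaces
\begin{align*}
\mc X&:=\{\eta\in C^4([0,T];\mc H)\ |\ \eta(0)=0\}\,,\\
\mc Y&:=C^2([0,T];\PP\mc H)\times\{f\in C^4([0,T];\QQ\mc H)\ |\ f(0)=0\}\times\PP\mc H\,.
\end{align*}
The third factor of $\mc Y$ will carry a terminal condition.

\subsection{The approximate solution}

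Fix a radial function $\chi\in C^\infty_c(\{|b|<1\})$ with $0\leq\chi\leq1$ and $\chi(0)=1$. Fix also an even function $\chi_0\in C^\infty_c(]-1,1[)$ with the same two properties. Let $\phi$ be the odd function on $\T$ such that $\phi'(\vt)=\chi_0(M^{10}\vt)-c_0M^{-10}$ for $|\vt|\leq\pi$, where $c_0=\frac1{2\pi}\int\chi_0$. Thus
\[
-M^{-10}\leq\phi'\leq1\,,\qquad|\phi'(0)-1|\leq M^{-10}\,,\qquad\|\phi\|_{C^j}\leq C_jM^{10j}\,.
\]
We set
\[
\xi_0:=-z(t)\,\chi(b)\,\phi(\vt)\,,\qquad\wt F:=F+D_\eps\xi_0\,,\qquad\wt B:=B+D_\eps\D\xi_0\,,\qquad\wt H:=-\wt B\wt F^{-1}\,.
\]
Since $\|X\|_6\leq M$, on $\{|b|\leq1\}$ the coefficients differ from their values at $b=0$ by $O(M^C\ell)$. This holds in $C^4_tW^{3,\infty}$ for $F,\vr,\mu$, and in $C^2_tW^{3,\infty}$ for $B$. We draw three consequences.

First, $F^\sharp z=(y/r)e$ at $b=0$, and $\nabla_\eps(\chi\phi)=\chi\phi'e^\perp+O(\eps)$. Hence
\begin{equation}\label{eq:det}
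\det\wt F=1+O(M^C\ell)\qquad\mbox{in }C^1_tL^\infty\,.
\end{equation}

Second, by \eqref{eq:hess}, on $\{|b|\leq1\}$ we have
\[
\wt H=H(t,0)-\chi\phi'\,\Lambda\,\nu^\perp\otimes\nu^\perp+O(M^C\ell)\,.
\]
Elsewhere $\wt H=H$. By \eqref{eq:ident}, $|\Lambda|\leq CM^4$. Treating separately the cases $\phi'\geq0$ and $\phi'<0$, we get
\begin{equation}\label{eq:Htilde}
\wt H\leq K_0+K_1+\frac1{2M}\,.
\end{equation}

Third, we claim that
\begin{equation}\label{eq:res}
\|(\mc E(\xi_0),0)\|_{\mc Y}\leq M^C\ell\,.
\end{equation}
Indeed, we may freeze the coefficients at $b=0$, at the cost of such an error. Then $(D_\eps\xi_0)^T\D\xi_0$ is a multiple of $\nabla_\eps(\chi\phi)^2$, and $(D_\eps\xi_0)^\sharp\xi_0=0$. Since $-B^T=F^TH$, identity \eqref{eq:ident} shows that the linear terms are
\[
\frac{\Lambda}{r^2}\;\PP(\chi\phi\,e^\perp)\qquad\mbox{and}\qquad-\frac yr\;\QQ(\chi\phi\,e)\,.
\]
Let $\Phi$ be the primitive of $\phi$ with zero mean. Then $\chi\phi\,e^\perp=\nabla_\eps(\chi\Phi)-\eps\,\Phi\nabla\chi$. So both terms are $O(M^C\eps)$, and \eqref{eq:res} follows.

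\subsection{The correction}\label{ss:corr}

We write $\xi=\xi_0+\eta$, and impose $\PP(\vr\wt F^T\eta)=0$ at $t=T$. The problem becomes
\begin{equation}\label{eq:fix}
L\eta+\mc N(\eta)=-(\mc E(\xi_0),0)\,,
\end{equation}
where
\begin{align*}
L\eta&:=\Big(\PP\big[\wt F^T\D\eta-\wt B^T\eta\big]\,,\ \QQ\big[\wt F^\sharp\eta\big]\,,\ \PP\big[\vr\wt F^T\eta\big]_{|t=T}\Big)\,,\\
\mc N(\eta)&:=\Big(\PP\big[(D_\eps\eta)^T\D\eta\big]\,,\ \tfrac12\,\QQ\big[(D_\eps\eta)^\sharp\eta\big]\,,\ 0\Big)\,.
\end{align*}
Here we have used that $(D_\eps\eta)^T\D\xi_0+(D_\eps\D\xi_0)^T\eta$ is a gradient, and that $(D_\eps\eta)^\sharp\xi_0$ and $(D_\eps\xi_0)^\sharp\eta$ have the same divergence. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:linear}
The operator $L:\mc X\to\mc Y$ is an isomorphism, and $\|L^{-1}\|\leq M^C$.
\end{lemma}

By \eqref{eq:bil}, $\mc N$ is a bounded quadratic map from $\mc X$ to $\mc Y$. By \eqref{eq:res}, the contraction principle gives a solution of \eqref{eq:fix} with
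\[
\|\eta\|_{\mc X}\leq M^C\ell\,,
\]
which depends continuously on $y$. In particular $\eta$ and $D_\eps\eta$ are $O(M^C\ell)$ in $C^4_tL^\infty$. Together with \eqref{eq:Htilde}, this gives (i). It also gives (ii), because $\phi(0)=0$ and $\Gamma$ involves only $\dot X$ and $\ddot X$. Finally, $\dot X_+-\dot X$ is $O(M^C\ell)$ in $L^2\cap L^\infty$ and its gradient is $O(M^C)$. This gives the last assertion in (iii).

\subsection{Higher regularity}

Equation \eqref{eq:fix} is polynomial in $\eta$ and in the data $(F,B,\vr,\mu,\xi_0)$, and it is invariant under translations in $(b,\vt)$. Its linearisation $L+\mc N'(\eta)$ is invertible, with inverse bounded by $M^C$. The translates of the data are smooth functions of the translation parameter. By the implicit function theorem, so are the translates of $\eta$. Hence all derivatives of $\eta$ in $(b,\vt)$ belong to $\mc X$.

Apply $\partial_b^i\partial_\vt^j$ to \eqref{eq:fix}. Then $(L+\mc N'(\eta))\,\partial_b^i\partial_\vt^j\eta$ is a sum of products of derivatives of the data and of lower order derivatives of $\eta$. We estimate them by \eqref{eq:bil}, measuring the differentiated $F$ and $B$ in $H^2$. For $|i|\leq k-3$ these norms are at most $C_k\|X\|_k$, whatever $j$ is, because $F$ and $B$ do not depend on $\vt$. By induction on $|i|+j$,
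\begin{equation}\label{eq:high}
\|\partial_b^i\partial_\vt^j\xi\|_{\mc X}\leq C_{k,j}\,(M+\|X\|_k)^{C_{k,j}}\qquad\mbox{for }|i|\leq k-3\,,\ j\geq0\,.
\end{equation}
The exponents depend only on $k$ and $j$, and no constant depends on $\eps$.

The restriction of a function $f$ to $\{\vt=e^\perp\cdot b/\eps\}$ has $L^2$ norm at most $C(\|f\|_{L^2}+\|\partial_\vt f\|_{L^2})$. By \eqref{eq:high}, we control $k-1$ derivatives of $D_\eps\xi$ in $b$, together with any number of derivatives in $\vt$. So \eqref{eq:ansatz} gives $X_+\in\mc S_T$ and the remaining bounds in (iii), after enlarging $A_0$ if necessary.

\subsection{Smallness before the amplification}

We now prove (iv). From now on $C$ may depend on $k,A,\vr,\alpha$. Set $j:=2k+2$. By \eqref{eq:high},
\begin{equation}\label{eq:poly}
\|\xi\|_{C^4_tH^{2j}}\leq M^C\,.
\end{equation}
Write $\xi=\overline\xi+\xi^\circ$, where $\overline\xi$ is the mean in $\vt$. Let $w:=F(t,\ell b)e$.

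We have $\nabla_\eps f\wedge v=-(v\cdot e)\,\partial_\vt f+\eps\nabla_bf\wedge v$. Also, the wedge product of two $\nabla_\eps$-gradients contains a factor $\eps$. So, taking $\curl_\eps$ and $\dv_\eps$ in $\mc E(\xi)=0$, we obtain
\[
\partial_\vt\big[w\cdot(\D\xi+H\xi)\big]=\eps R_1\,,\qquad\partial_\vt\big[w^\perp\cdot\xi\big]=\eps R_2\,.
\]
Here $R_1$ is a sum of linear and quadratic terms in the first derivatives of $\xi$ and $\D\xi$, with coefficients independent of $\vt$. The same holds for $R_2$, which involves $\xi$ only. Both have zero mean, so the terms which contain only $\overline\xi$ may be discarded. Integrating in $\vt$, we find
\begin{equation}\label{eq:ode}
w\cdot(\D\xi^\circ+H\xi^\circ)=\eps R_1^\circ\,,\qquad w^\perp\cdot\xi^\circ=\eps R_2^\circ\,.
\end{equation}
Let $\mc O$ be either the \emph{inner} region $\{|b|<1\}\times\T$ or the \emph{outer} region $\{|b|>1\}\times\T$. By \eqref{eq:poly}, at each time,
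\[
\|R_1^\circ\|_{L^2(\mc O)}+\sum_{i\leq2}\|\partial_t^iR_2^\circ\|_{L^2(\mc O)}\leq M^C\sum_{i\leq2}\|\partial_t^i\xi^\circ\|_{H^1(\mc O)}\,.
\]

In the outer region set $\varpi\equiv1$ and $c_{\mc O}:=0$. In the inner region set $c_{\mc O}:=1$ and
\[
\varpi(t):=\exp\big(-\kappa_1\,|I\cap[t,T]|\big)\,,\qquad\mbox{where }\ \kappa_1|I|=j\log(1/\eps)\,.
\]
Then $\kappa_1\leq\kappa/2\leq M^C$. In the inner region, $\varpi=\eps^j$ on $[0,t']$ and $\varpi=1$ on $[T-1/M,T]$. Define
\[
N_m:=\sup_{t\in[0,T]}\ \frac1{\varpi(t)}\sum_{i\leq2}\|\partial_t^i\xi^\circ(t)\|_{H^m(\mc O)}\,.
\]
We claim that
\begin{equation}\label{eq:N}
N_0\leq M^C\,(\eps N_1+c_{\mc O})\,.
\end{equation}

The second equation in \eqref{eq:ode} bounds the component of $\xi^\circ$ orthogonal to $w$. Set $\nu_b:=w/|w|$ and $Y:=\nu_b\cdot\xi^\circ$. The first equation gives
\[
\vr\,\ddot Y+\mu\,\dot Y-V_b\,Y=f\,,\qquad V_b:=\vr\,|\dot\nu_b|^2-\nu_b\cdot H\nu_b\,,\qquad\|f/\varpi\|_{L^\infty_tL^2(\mc O)}\leq M^C\eps N_1\,.
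\]
We have $Y(0)=0$, and $\|Y(T)\|_{L^2(\mc O)}\leq M^C(\eps N_1+c_{\mc O})$. In the inner region the latter follows from \eqref{eq:poly}. In the outer region $\xi=\eta$, and it follows from the terminal condition $\curl_\eps(\vr F^T\xi)=0$. After subtracting from $Y$ a function supported in $[T-1/M,T]$, we may assume that $Y(T)=0$ and that $f/\varpi$ is bounded by the right-hand side of \eqref{eq:N}.

Set $Z:=Y/\varpi$ and $k_1:=\dot\varpi/\varpi$. Multiplying the equation by $-Y/\varpi^2$, we get
\[
\int_0^T\Big(\vr\,\dot Z^2-\mu\,Z\dot Z+\big(V_b-\vr\,k_1^2-\mu\,k_1\big)Z^2\Big)\,dt=-\int_0^T\frac f\varpi\,Z\,dt\,.
\]
Where $k_1=0$, we use $V_b\geq-K$. Where $k_1\neq0$, we have $t\in I$ and $|b|<1$. There $V_b\geq\kappa^2-1$, $\vr\leq2$ and $|\mu|\leq1$, so the coefficient of $Z^2$ is non-negative, as $\kappa$ is large. By \eqref{eq:T0}, the left-hand side is thus at least $\frac12\vr_*\int\dot Z^2$.

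Integrating over $\mc O$, we bound $Y/\varpi$ and $\dot Y/\varpi$ in $L^2_tL^2(\mc O)$. The equation then bounds $\ddot Y/\varpi$ in the same space. This bounds $Y/\varpi$ and $\dot Y/\varpi$ uniformly in time, and the equation does the same for $\ddot Y/\varpi$. So \eqref{eq:N} is proved.

By \eqref{eq:poly}, $N_{2j}\leq\eps^{-j}M^C$. Interpolation gives $N_1\leq M^C\eps^{-1/2}N_0^{1-1/(2j)}$. Inserting this into \eqref{eq:N} and using Young's inequality, we obtain $N_0\leq M^C(\eps^j+c_{\mc O})$. Adding the two regions, we find
\[
\|\xi^\circ\|_{C^2([0,t'];L^2)}\leq M^C\eps^{2k+2}\,,\qquad\mbox{hence}\qquad\|\xi^\circ\|_{C^2([0,t'];H^{k+1})}\leq M^C\eps^{k+1}
\]
by interpolation with \eqref{eq:poly}. Finally, by \eqref{eq:ansatz},
\[
\|X_+-X\|_{C^2([0,t'];H^k)}\leq C\,\ell^{-k}\,\eps\,\Big(\|\overline\xi\|_{C^2_tH^k}+\eps^{-k}\|\xi^\circ\|_{C^2([0,t'];H^{k+1})}\Big)\leq\eps\,M^C\,.
\]
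This completes the proof of Proposition \ref{p:layer}.\qed

\section{Blow-up: proof of Theorem \ref{th:blow}}\label{s:cascade}

\subsection{The inductive step}

Let $Q$ be a large absolute constant, to be fixed below.

\begin{defin}
Let $0<\psi<1$ and $P:=\psi^{-1/Q}$. A \emph{configuration of size $\psi$} consists of a solution $X\in\mc S_T$ with $T\leq T_0$ and $H\leq K$, a unit vector $e$, a time $t_*\in\,]0,T[$ and an amplitude $y$ with $y(t_*)=1$, such that, at the label $a=0$:
\begin{enumerate}[(a)]
\item $\|F\|_{C^4}+\|\Gamma\|_{C^2}\leq P$;
\item $p(t_*)=\psi$, $\ \lambda:=-\dot p(t_*)\geq1/P$, $\ g(t_*)\geq1/P$ and $T=t_*+\psi/\lambda$;
\item $\Omega(t_*)=0$;
\item $\Lambda\geq-\psi^6$ on $[0,T]$.
\end{enumerate}
\end{defin}

\begin{prop}\label{p:step}
One can choose $Q$ so that the following holds for small $\psi$. Consider a configuration of size $\psi$, with $H\leq K_0\leq K-2\psi$. Let $A,M,\eps$ be as in Proposition \ref{p:layer}, with $M\geq\max\{\psi^{-10},\|X\|_6,1/T\}$.

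Then Proposition \ref{p:layer}, applied to a suitable multiple of $y$, gives a solution $X_+$ whose restriction to a shorter interval belongs to a configuration $(X_+,e_+,t_+,y_+)$ of size $\psi_+:=\psi^{5Q}$. Moreover,
\[
t_+>t_*\,,\qquad H_+\leq K_0+2\psi\,,\qquad|e_+-e|\leq\psi\,,\qquad|F_+(t_*,0)\,e_+|\leq\psi\,,
\]
and there is an interval $I\subset\,]t_*,t_+[$ on which $V_+\geq\kappa^2$, with $\kappa|I|\geq\psi^{-1/21}$.
\end{prop}

\begin{proof}
We write $f\lesssim f'$ for $|f|\leq CP^Cf'$, where $C$ does not depend on $Q$. We choose $Q$ so large that the finitely many factors $CP^C$ below are at most $\psi^{-1/100}$ for small $\psi$. The symbol $o(1)$ refers to the limit $\psi\to0$.

By (a) and $\det F=1$, the function $1/r$, the $C^4$ norms of $r$ and $\nu$, and the $C^2$ norms of $p$, $g$ and $V$ are all $\lesssim1$. Set $\tau:=\psi/\lambda$, so that $\psi\lesssim\tau\lesssim\psi$. By Lemma \ref{l:mono}, $0\leq y\leq1$ on $[0,t_*]$, and (c) gives $\dot y(t_*)=\dot r(t_*)/r(t_*)$. Hence $\|y\|_{C^4}\lesssim1$.

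\medbreak\noindent\emph{Step 1: choice of the layer.}
Let
\[
G(s):=(1-s)\Big(\frac{s^2}2-\frac{s^3}6\Big)\,,\qquad s_0:=\frac{3-\sqrt3}2\,.
\]
Then $s_0>1/2$, $G'>0$ on $]0,s_0[$ and $G'<0$ on $]s_0,1]$. We take a parameter $\Xi$ in an interval $[\Xi_1,\Xi_2]\subset\,]0,G(s_0)[$, whose endpoints are absolute constants chosen in Step 3. All estimates are uniform in $\Xi$. Write $r_*=r(t_*)$ and $g_*=g(t_*)$, and set
\[
\varsigma:=\psi^{1/20}\,,\qquad\delta:=\Xi\,\psi^2\tau^2\,\frac{r_*}{g_*}\,,\qquad\mathfrak a:=\frac{r_*-\psi\tau^2\varsigma^2}\delta\,,\qquad e_+:=\frac{e+\delta\,e^\perp}{\sqrt{1+\delta^2}}\,.
\]
Then $\delta\lesssim\psi^4$ and $0<\mathfrak a\lesssim\psi^{-4}$. By (d), Proposition \ref{p:layer} applies to the amplitude $\mathfrak a\,y$, with $K_1=\psi$. It gives $X_+$, with $H_+\leq K_0+2\psi$. By (ii), condition (a) holds for $X_+$ with $P_+=\psi_+^{-1/Q}=\psi^{-5}$.

\medbreak\noindent\emph{Step 2: the new material line.}
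On $[t_*,T]$ we use the variable $s:=(t-t_*)/\tau\in[0,1]$. We write $O_i(\psi^c)$ for a function whose $C^i$ norm in $s$ is $\lesssim\psi^c$. Decompose $F_+e_+=m\,\nu+h\,\nu^\perp$. Since $Fe^\perp\cdot\nu^\perp=1/r$, property (ii) gives
\[
m=x+O_2(\psi^4)\,,\qquad h=\frac\delta r+O_2(\psi^8)\,,\qquad\mbox{where }\ x:=r-\delta\,\mathfrak a\,y\,.
\]
The function $x$ solves $\ddot x=Vx+p$. By (c),
\[
x(t_*)=\psi\tau^2\varsigma^2\,,\qquad\dot x(t_*)=x(t_*)\,\dot r(t_*)/r_*\,.
\]
By (b), $p=\psi\,(1-s+O_1(\psi))$. Therefore
\[
m=\psi\tau^2\big(\rr+O_2(\psi)\big)\,,\qquad h=\frac{\psi^2\tau^2}{g_*}\big(\Xi+O_2(\psi)\big)\,,\qquad\mbox{where }\ \rr(s):=\varsigma^2+\frac{s^2}2-\frac{s^3}6\,.
\]
Since $\rr\geq\psi^{1/10}$, it follows that
\[
\frac hm=\frac\psi{g_*}\Big(\frac\Xi\rr+O_2(\psi^{3/5})\Big)=O_2(\psi^{7/10})\,.
\]
Now $r_+=\sqrt{m^2+h^2}$, $\ \theta_+=\theta+\arctan(h/m)$ and $\Gamma_+e_+=p\,\nu-g\,\nu^\perp+O_2(\psi^4)$. We deduce
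\begin{equation}\label{eq:new}
\begin{gathered}
r_+=\psi\tau^2\big(\rr+O_2(\psi)\big)\,,\qquad p_+=\psi\Big(1-s-\frac\Xi\rr+O_1(\psi^{3/5})\Big)\,,\\
g_+=g_*\,(1+o(1))\,,\qquad\dot\theta_+\lesssim\psi^{-3/10}\,.
\end{gathered}
\end{equation}
In particular $r_+(t_*)\leq\psi$. As $\partial_s^2\rr=1-s$, we also get
\begin{equation}\label{eq:V}
\tau^2V_+=\tau^2\,\frac{\ddot r_+-p_+}{r_+}=\frac{\Xi}{\rr^2}\,(1+o(1))\,,\qquad p_+=\psi\,\frac{G(s)-\Xi+o(1)}{\rr}\,.
\end{equation}
The last $o(1)$ holds in $C^1$.

Let $s^\sharp\in\,]s_0,1[$ be defined by $G(s^\sharp)=\Xi$. By \eqref{eq:V}, the equation $p_+=\psi_+$ has a unique solution $s_+=s^\sharp+o(1)$ near $s^\sharp$, which depends continuously on $\Xi$. Let $t_+:=t_*+\tau s_+$. At that time $-\dot p_+\geq c\lambda$, with $c>0$ absolute. So (b) holds for the new configuration, and its final time $T_+$ is smaller than $T$.

\medbreak\noindent\emph{Step 3: shooting.}
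Let $y_+$ be the amplitude associated with $(X_+,e_+)$ such that $y_+(t_+)=1$. By Lemma \ref{l:mono}, it is positive and increasing. We regard it as a function of $s$ and set $q:=\partial_s\log y_+$. Then $q\geq0$ and
\[
\partial_sq=\tau^2V_+-q^2\,,\qquad\Omega_+=\frac{r_+y_+}\tau\,\big(q-\partial_s\log r_+\big)\,.
\]
We use two comparison principles for this Riccati equation. For $k>0$ and $s'<s$,
\begin{equation}\label{eq:ric}
\begin{aligned}
\tau^2V_+\leq k^2\ \mbox{ on }[s',s]\quad&\Longrightarrow\quad q(s)\leq k+\frac1{s-s'}\,,\\
\tau^2V_+\geq k^2\ \mbox{ on }[s',s]\quad&\Longrightarrow\quad q(s)\geq k\tanh\big(k(s-s')\big)\,.
\end{aligned}
\end{equation}

Suppose first that $\Xi$ is small, so that $s^\sharp$ is close to $1$. By \eqref{eq:V} and \eqref{eq:ric} with $s'=1/10$,
\[
q(s_+)\leq C\sqrt\Xi+\frac1{s_+-1/10}\,,
\]
which is close to $10/9$. On the other hand, $\partial_s\log r_+(s_+)$ is close to $3/2$. We can thus fix $\Xi_1$ such that $\Omega_+(t_+)<0$ when $\Xi=\Xi_1$.

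Suppose next that $\Xi$ is close to $G(s_0)$. On $[0,2\varsigma]$ we have $\rr\leq3\varsigma^2$, hence
\begin{equation}\label{eq:window}
\tau^2V_+\geq\frac{\Xi}{10\,\varsigma^4}\qquad\mbox{for }0\leq s\leq2\varsigma\,.
\end{equation}
By \eqref{eq:ric}, $q(\varsigma)\geq c\,\varsigma^{-2}$, whereas $\partial_s\log r_+\leq C/\varsigma$. So $\Omega_+>0$ at $s=\varsigma$. By \eqref{eq:ident} and \eqref{eq:V},
\[
\partial_s\Omega_+=\tau\psi\;\frac{\Xi-G(s)+o(1)}{\rr}\;y_+\,.
\]
The fraction is positive on $[\varsigma,1/2]$. It is bounded below by an absolute positive constant on $[1/4,1/2]$, and by $-C\,(G(s_0)-\Xi)-o(1)$ on $[1/2,1]$. By \eqref{eq:ric}, $q\leq C$ on $[1/4,1]$, so that $y_+(1)\leq C\,y_+(1/4)$. These constants do not depend on $\Xi$. We can thus fix $\Xi_2$ such that $\Omega_+(t_+)>0$ when $\Xi=\Xi_2$.

By (ii), $\Omega_+(t_+)$ is a continuous function of $\Xi$. So it vanishes for some $\Xi\in[\Xi_1,\Xi_2]$. This is condition (c).

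\medbreak\noindent\emph{Step 4: amplification and the sign of $\Lambda_+$.}
Let $I=[t',t'']:=[t_*+\varsigma\tau,\,t_*+2\varsigma\tau]$. By \eqref{eq:window}, $V_+\geq\kappa^2$ on $I$, with $\kappa=c/(\tau\varsigma^2)$. Hence $\kappa|I|=c/\varsigma\geq\psi^{-1/21}$.

For $s\geq\varsigma$, \eqref{eq:ric} gives $q\leq C\varsigma^{-2}$. By \eqref{eq:new}, $\Omega_+\dot\theta_+\lesssim\psi^{8/5}\,y_+$, which is much smaller than $g_+y_+$. So $\Lambda_+\geq0$ for $t\geq t'$.

For $t\leq t'$, we use that
\[
y_+(t')\cosh(\kappa|I|)+\dot y_+(t')\,\frac{\sinh(\kappa|I|)}\kappa\leq y_+(t'')\leq1\,.
\]
By (a) for $X_+$, the functions $r_+,\dot r_+,g_+,\dot\theta_+,V_+$ are bounded by $\psi^{-C}$. As $y_+$ is increasing and $\ddot y_+=V_+y_+$, we get $y_++\dot y_+\leq\psi^{-C}e^{-c/\varsigma}$ on $[0,t']$. Hence $|\Lambda_+|\leq\psi_+^6$ on that interval. This is condition (d).
\end{proof}

\subsection{The first configuration}\label{ss:first}

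\paragraph*{The background flow.}
Fix $\beta<\beta_1<1$ and a point $x_0$ where $\nabla\rho_0\neq0$. For small $\omega>0$, take $(x-x_0)/\omega$, $\ t/\omega^{1-\beta_1}$, $\ u/\omega^{\beta_1}$ and $\rho/\rho_0(x_0)$ as new variables and unknowns. This gives \eqref{eq:E} again, with initial density and damping coefficient
\[
\vr(a)=\frac{\rho_0(x_0+\omega a)}{\rho_0(x_0)}\qquad\mbox{and}\qquad\alpha\,\rho_0(x_0)^{\gamma-1}\,\omega^{1-\beta_1}\,.
\]
We call this coefficient $\alpha$ again. We shall construct a rescaled initial velocity whose $L^2\cap C^\beta$ norm is bounded independently of $\omega$. The original one then has norm $O(\omega^{\beta_1-\beta})$.

Let $e_\star:=-\nabla\vr(0)/|\nabla\vr(0)|$. Let $\chi_1$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,+\infty[$. We call $X_0$ the flow of the smooth local solution with initial density $\vr$ and initial velocity
\[
U(a):=-\chi_1(|a-e_\star^\perp|)\,(a-e_\star^\perp)^\perp+(1+\omega)\,\chi_1(4|a|)\,a^\perp\,.
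\]
Near the origin, $DU$ generates a rotation at rate $\omega$. So $\dot\theta(0)=\omega$ for every $e$. By \eqref{eq:Gamma},
\[
\Gamma=\mathbf g\otimes\nabla\vr(0)\,,\qquad\mathbf g(t):=-\ddot X_0(t,0)+\frac{\alpha\,(1-\gamma)}{1-\alpha t}\,\dot X_0(t,0)\,.
\]

Consider the limit problem, with $\vr\equiv1$ and $\alpha=\omega=0$. The small vortex lies in the region where the large one rotates rigidly. The vorticity equation shows that it is simply carried along, and that the particle $a=0$ turns clockwise around $e_\star^\perp$ with unit angular speed. Thus $\mathbf g(0)=-e_\star^\perp$ and $\dot{\mathbf g}(0)=-e_\star$ in the limit problem.

For $\omega>0$, the vectors $\mathbf g(0)$ and $\dot{\mathbf g}(0)$ are computed from $\nabla\Pi$ and $\partial_t\nabla\Pi$ at $t=0$. These solve elliptic equations for the operator $\dv(\vr^{-1}\nabla\,\cdot)$. As $\omega\to0$, the function $\vr$ stays between two positive constants and tends to $1$ locally uniformly, and its derivatives tend to $0$ uniformly. By the energy estimates for that operator, $\nabla\Pi(0)$ and $\partial_t\nabla\Pi(0)$ converge in every $H^k$. So $\mathbf g(0)\to-e_\star^\perp$ and $\dot{\mathbf g}(0)\to-e_\star$.

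Let $\overline e$ be the unit vector near $e_\star$ which is orthogonal to $\mathbf g(0)$. The number $-\overline e\cdot\nabla\vr(0)$ is positive and comparable to $\omega$. Hence, for small $\omega$, the functions associated with $\overline e$ satisfy
\begin{equation}\label{eq:base}
p(0)=0\,,\qquad\dot p(0)=:\lambda_0>0\,,\qquad g(0)=:-\kappa_0^2<0\,,\qquad0<\dot\theta(0)=\omega\leq\frac{\kappa_0}{20}\,.
\end{equation}
We fix such an $\omega$. We then fix $K$ and $T_0$ as in \eqref{eq:T0}, such that $X_0\in\mc S_{T_0}$ and its Hessian is at most $K-1$.

\paragraph*{A strong shear.}
Let $\tau$ be small. Until the end of this subsection we work on $[0,2\tau]$, constants may depend on $X_0$, and $o(1)$ refers to $\tau\to0$.

The derivative of $p(0)$ with respect to the angle of $e$, at $\overline e$, equals $\kappa_0^2\neq0$. So there is $e_0=\overline e+O(\tau)$ for which $p(\tau)=0$. We give the index $0$ to the functions associated with $(X_0,e_0)$, and let $y_0$ be the amplitude with $\dot y_0(0)=1$. For $\Xi\in[1/4,1]$, set
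\[
\delta:=\Xi\,\lambda_0\,\tau^3\,,\qquad v:=\frac{\kappa_0}\delta\,,\qquad e_1:=\frac{-e_0+\delta\,e_0^\perp}{\sqrt{1+\delta^2}}\,.
\]
The amplitude $-(v/\delta)\,y_0$ has size $O(\tau^{-6})$ in $C^4$. For this amplitude, $\Lambda=(v/\delta)(2\omega+O(\tau))>0$. So Proposition \ref{p:layer} applies with $K_1=0$, $M=M_0:=\tau^{-20}$ and $\eps=M_0^{-A}$. We call $X_1$ the resulting solution.

From now on, functions without index are associated with $(X_1,e_1)$. Write
\[
Fe_1=m\,\nu_0+h\,\nu_0^\perp\,,\qquad\Gamma e_1=\mathsf p\,\nu_0-\mathsf g\,\nu_0^\perp\,.
\]
By (ii), $m\sqrt{1+\delta^2}=-r_0+v\,y_0+O(\delta)$ in $C^1$. Using also \eqref{eq:base}, we find
\begin{gather*}
m(0)=-1+o(1)\,,\qquad\dot m=v\,(1+O(\tau))\,,\qquad h=\delta\,(1+O(\tau))\,,\qquad\dot h=O(\delta)\,,\\
\mathsf p=\lambda_0(\tau-t)+O(\tau^2)\,,\qquad\dot{\mathsf p}=-\lambda_0+O(\tau)\,,\qquad\mathsf g=\kappa_0^2+O(\tau)\,.
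\end{gather*}
Moreover $r^2=m^2+h^2$, $\ rp=m\,\mathsf p-h\,\mathsf g$ and $rg=m\,\mathsf g+h\,\mathsf p$. Since $m=O(\tau^{-2})$ and $v\delta=\kappa_0$,
\begin{equation}\label{eq:rot}
\dot\theta=\dot\theta_0+\frac{m\dot h-h\dot m}{r^2}=\omega+o(1)-\frac{\kappa_0+o(1)}{r^2}\,.
\end{equation}

\paragraph*{The second layer.}
Let $y$ be the amplitude with $\Omega(0)=1$, and set $\sigma:=y/r$. By \eqref{eq:ident},
\[
\dot\sigma=\frac\Omega{r^2}\,,\qquad\dot\Omega=-rp\,\sigma\,,\qquad\sigma(0)=0\,.
\]
We have
\[
\int_0^{\tau^2}\frac{dt}{r^2}=\frac{\pi}{\kappa_0}+o(1)\,,\quad\int_0^{\tau^2}|rp|\,dt=o(1)\,,\quad\int_{\tau^2}^{2\tau}\frac{dt}{r^2}=o(1)\,,\quad\int_{\tau^2}^{2\tau}|rp|\,dt=O(1)\,.
\]
So, on $[0,\tau^2]$, we have $\Omega=1+o(1)$ and $\sigma=(1+o(1))\int_0^tr^{-2}$. It follows that $\sigma=\pi/\kappa_0+o(1)$ at all times where $m\geq3$. Integrating the equation for $\Omega$, we get
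\begin{equation}\label{eq:Om}
\Omega(s\tau)=1-\frac\pi\Xi\Big(\frac{s^2}2-\frac{s^3}3\Big)+o(1)\qquad\mbox{for }0\leq s\leq2\,.
\end{equation}
In particular $|\Omega|\leq10$.

We check that $\Lambda=\sigma\,(m\,\mathsf g+h\,\mathsf p)-2\,\Omega\,\dot\theta$ is positive.
\begin{itemize}
\item Where $m\leq3$, we have $t\leq\tau^2$ and $\Omega=1+o(1)$. By \eqref{eq:rot}, $\dot\theta\leq\kappa_0/20-\kappa_0/9+o(1)$. The first term of $\Lambda$ is at least $-o(1)$, because $\sigma|m|\leq C/v$ when $m\leq0$.
\item Where $m\geq3$, the first term is at least $3\pi\kappa_0-o(1)$. By \eqref{eq:rot}, $|2\,\Omega\,\dot\theta|\leq4\kappa_0$.
\end{itemize}

On $[\tau/2,2\tau]$ we have $h/m=O(\tau^4)$ in $C^1$. So $p=\mathsf p+O(\tau^4)$ in $C^1$, and $g=\kappa_0^2+o(1)$. Set $\psi_1:=\tau^{7Q}$. The equation $p=\psi_1$ has a unique solution $t_1=\tau(1+o(1))$ in that interval, which is continuous in $\Xi$. By \eqref{eq:Om},
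\[
\Omega(t_1)=1-\frac{\pi}{6\,\Xi}+o(1)\,.
\]
This changes sign on $[1/4,1]$, so we can choose $\Xi$ such that $\Omega(t_1)=0$. Finally, (a) holds with $P=\tau^{-7}$. After normalising $y$ and shortening the time interval, we have obtained a configuration of size $\psi_1$. Its Hessian is at most $K-1+1/M_0$.

\subsection{End of the argument}

Fix an integer $A\geq A_0$ such that $A^2\geq5Q$ and $A(1-\beta)\geq A_0+1$. Set
\[
\eps_n:=M_n^{-(n+A)}\,,\qquad M_{n+1}:=\eps_n^{-(n+A)}\quad(n\geq0)\,,\qquad\psi_{n+1}:=\psi_n^{5Q}\quad(n\geq1)\,.
\]
Then $M_n\geq\psi_n^{-10}$ for $n\geq1$. If $\tau$ is small, $1/M_0+2\sum\psi_n\leq1$.

We apply Proposition \ref{p:step} repeatedly, with the parameters $(M_n,\eps_n)$ at step $n$. Its hypotheses persist. Indeed, (iii) gives $\|X_{n+1}\|_6\leq\eps_n^{-A_0}\leq M_{n+1}$, the Hessian increases by at most $2\psi_n$ at step $n$, and all time intervals contain $[0,\tau/2]$. We obtain configurations $(X_n,e_n,t_n,y_n)$ of size $\psi_n$, on intervals $[0,T_n]$. The times $t_n$ increase to a limit $T^*\leq2\tau$. For $n\geq2$ we also obtain intervals $I_n\subset\,]t_{n-1},t_n[$, with rates $\kappa_n$.

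Fix $k$, and let us check that (iv) applies at step $n$ when $n$ is large.
\begin{itemize}
\item For any $k'\geq6$, the ratios $\varkappa_n:=\log(2+\|X_n\|_{k'})/\log M_n$ satisfy, by (iii),
\[
\varkappa_{n+1}\leq C_{k'}\,\frac{\varkappa_n+n+A}{(n+A)^2}\,.
\]
So $\varkappa_n\to0$, and $\|X_n\|_{4k+5}\leq M_n$ for large $n$.
\item We have $\log(1/\eps_n)\leq((n+A)!)^3\log M_0$. On the other hand, $\kappa_n|I_n|\geq\psi_{n-1}^{-1/21}$ grows doubly exponentially in $n$.
\item We have $T_n-t_n\geq\psi_n^2\geq1/M_n$.
\end{itemize}
Hence, for large $n$,
\begin{equation}\label{eq:conv}
\|X_{n+1}-X_n\|_{C^2([0,t_{n-1}];H^k)}\leq\eps_nM_n^{C}\leq\frac1{M_n}\,.
\end{equation}

So $X_n-\id$ converges in $C^2([0,T];H^k)$, for all $k$ and all $T<T^*$. The limit $X$ solves \eqref{eq:L}. It defines a smooth solution of \eqref{eq:E} with initial density $\vr$ and initial velocity $\dot X(0)\in H^\infty$. By Proposition \ref{p:local}, this is the only such solution. By (iii),
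\[
\|\dot X(0)-U\|_{L^2\cap C^\beta}\leq\sum_{n\geq0}\frac1{M_n}\leq1\,.
\]

By Proposition \ref{p:step}, $|DX_{n+1}(t_n,0)\,e_{n+1}|\leq\psi_n$. With \eqref{eq:conv}, this gives $DX(t_n,0)\,e_{n+1}\to0$. Since $\rho(t,X(t,a))=\vr(a)$, we have
\[
\nabla\rho\big(t_n,X(t_n,0)\big)\cdot DX(t_n,0)\,e_{n+1}=\nabla\vr(0)\cdot e_{n+1}\,.
\]
The right-hand side stays away from zero, because $e_n=-\overline e+O(\tau)$ uniformly in $n$. Therefore $\|\nabla\rho(t_n)\|_{L^\infty}\to+\infty$, and the solution cannot be continued beyond $T^*$. The transport equation for $\rho$ then forces $\int\|\nabla u\|_{L^\infty}dt$ to diverge.

In the original variables, the lifespan is at most $4\tau$ and $\|u_0\|_{L^2\cap C^\beta}\leq C\omega^{\beta_1-\beta}$. Taking first $\omega$ and then $\tau$ small, we obtain Theorem \ref{th:blow}.\qed

\appendix

\section{Appendix: proof of Lemma \ref{l:linear}}

Set $\mathsf d:=\det\wt F$. The coefficients $\wt F$ and $\wt B$ are bounded by $M^C$ in $C^4_tW^{3,\infty}$ and $C^2_tW^{3,\infty}$ respectively. By \eqref{eq:bil}, $L$ maps $\mc X$ continuously into $\mc Y$. We first solve $L\eta=(f_1,f_2,f_3)$ with $L^2$ in place of $\mc H$.

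\paragraph*{The stationary problem.}
Let $S(t)v:=\PP(\vr\wt F^Tv)+\QQ(\wt F^\sharp v)$. In the unknown $v'=\wt F^\sharp v$, the equation $S(t)v=f$ reads
\[
\QQ v'=\QQ f\,,\qquad\PP\big(\vr\,\mathsf d^{-1}\wt F^T\wt F\,v'\big)=\PP f\,.
\]
The matrix in the second equation lies between $M^{-C}$ and $M^C$. By the Lax--Milgram theorem, $S(t)$ is invertible on $L^2$. Its inverse is bounded by $M^C$, together with four time derivatives.

\paragraph*{The two-point problem.}
After subtracting $S(t)^{-1}\big(f_2(t)+\frac tTf_3\big)$ from $\eta$, we may assume that $f_2=0$ and $f_3=0$. Then $\eta$ must belong to
\[
\mc V:=\big\{\eta\in H^1_0(0,T;L^2)\ \big|\ \QQ(\wt F^\sharp\eta)=0\big\}\,.
\]
The fields $\wt F^\sharp\eta'$, with $\eta'\in\mc V$, fill $H^1_0(0,T;\PP L^2)$. We test the first equation against them, and use $-\wt B^T=\wt F^T\wt H^T$ and $\wt F\wt F^\sharp=\mathsf d\,I$. The equation is then equivalent to
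\[
\mathfrak b(\eta,\eta'):=\iint\Big(\vr\,\dot\eta\cdot\partial_t(\mathsf d\,\eta')-\mathsf d\,\big(\mu\,\dot\eta+\wt H^T\eta\big)\cdot\eta'\Big)=-\iint f_1\cdot\wt F^\sharp\eta'\qquad\mbox{for all }\eta'\in\mc V\,.
\]
At each point $(b,\vt)$ we have $\int_0^T|\eta|^2\leq T^2\int_0^T|\dot\eta|^2$. So \eqref{eq:T0}, \eqref{eq:det} and \eqref{eq:Htilde} give
\[
\mathfrak b(\eta,\eta)\geq\frac{\vr_*}2\iint|\dot\eta|^2\,.
\]
By the Lax--Milgram theorem there is a unique solution, and its norm in $H^1_tL^2$ is at most $M^C$ times the norm of the data.

\paragraph*{Regularity in time.}
For general data, the equations give
\[
S(t)\,\ddot\eta=f_1+\ddot f_2-\PP\big(\mu\,\wt F^T\dot\eta-\wt B^T\eta\big)-\QQ\big(2\,\partial_t\wt F^\sharp\,\dot\eta+\partial_t^2\wt F^\sharp\,\eta\big)\,.
\]
This bounds $\eta$ successively in $H^2_tL^2$, $C^2_tL^2$, $C^3_tL^2$ and $C^4_tL^2$. Each step costs a factor $M^C$.

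\paragraph*{Regularity in space.}
We apply the previous estimate to the derivatives of $\eta$ in $(b,\vt)$ of order at most $2$, and then to their $\nabla_\eps$-gradients. This is justified by difference quotients, since $\PP$ and $\QQ$ commute with translations. Each commutator is the product of a derivative of the coefficients, of order at most $3$, and a derivative of $\eta$ which has already been estimated. We conclude that $\|\eta\|_{\mc X}\leq M^C\|(f_1,f_2,f_3)\|_{\mc Y}$.\qed

{\small
\begin{thebibliography}{99}

\bibitem{AB} L. Alp\"oge, T. Buckmaster:
{\it Blowup for the Boussinesq equations with smooth forcing}. Preprint (2026).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu:
{\it Finite-time singularity formation for the three-dimensional Euler equations}. Preprint (2026), \texttt{arXiv:2611.26772}.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin:
{\it ``Fourier analysis and nonlinear partial differential equations''}. Springer, Heidelberg, 2011.

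\bibitem{BF} M. Bravin, F. Fanelli:
{\it Global existence for non-homogeneous incompressible inviscid fluids in presence of Ekman pumping}. \texttt{arXiv:2402.12592}.

\bibitem{B} Y. Brenier:
{\it The least action principle and the related concept of generalized flows for incompressible perfect fluids}. J. Amer. Math. Soc., {\bf 2} (1989), 225--255.

\bibitem{CHX} Chen, Hou, Xiang:
{\it On finite-time blow-up of the 2D inviscid Boussinesq equations}. Preprint (2026), cited here after \cite{SWZ}.

\bibitem{CWZZ} Q. Chen, D. Wei, P. Zhang, Z. Zhang:
{\it Nonlinear inviscid damping for 2-D inhomogeneous incompressible Euler equations}. \texttt{arXiv:2303.14858}.

\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente, L. Mart\'inez-Zoroa:
{\it Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\eps}$ force}. Preprint (2026), \texttt{arXiv:2605.29866}.

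\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa:
{\it Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}. \texttt{arXiv:2309.08495}.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, F. Zheng:
{\it Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}. Ann. PDE, {\bf 11} (2025), Paper No. 19.

\bibitem{D} R. Danchin:
{\it On the well-posedness of the incompressible density-dependent Euler equations in the $L^p$ framework}. J. Differential Equations, {\bf 248} (2010), 2130--2170.

\bibitem{DF} R. Danchin, F. Fanelli:
{\it The well-posedness issue for the density-dependent Euler equations in endpoint Besov spaces}. J. Math. Pures Appl. (9), {\bf 96} (2011), 253--278.

\bibitem{EP} T. M. Elgindi, F. Pasqualotto:
{\it From instability to singularity formation in incompressible fluids}. \texttt{arXiv:2310.19780}.

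\bibitem{OAI} OpenAI:
{\it Finite time blowup for the Euler equation}. Preprint (2026).

\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang:
{\it Finite-time blow-up for axisymmetric Euler equations with swirl}. Preprint (2026), \texttt{arXiv:2612.10322}.

\bibitem{V} M. Vishik:
{\it Hydrodynamics in Besov spaces}. Arch. Ration. Mech. Anal., {\bf 145} (1998), 197--214.

\bibitem{Z} F. Zheng:
{\it Finite-time blowup of the Euler equation without forcing}. Preprint (2026), \texttt{arXiv:2610.02509}.

\end{thebibliography}
}

\end{document}
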